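\documentclass[10pt,oneside]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Lower estimates on microstates free entropy without analyticity.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the microstates free entropy dimension of an $R^\omega$-embeddable tuple from below by the rank of any closable derivation that satisfies a one-sided Osgood condition. For groups this proves a conjecture of Shlyakhtenko. It also gives $\delta_0=\beta_1^{(2)}-\beta_0^{(2)}+1$ for finitely presented embeddable groups with second Novikov--Shubin invariant greater than $2$, including a family of Coxeter groups with property FA. For tuples with sufficiently regular conjugate variables we prove the sharp inequality $\chi\geq\frac n2\log(2\pi en/\Phi^*)$. In particular, $q$-semicircular families have finite microstates free entropy for all $-1<q<1$.
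\end{abstract}
\maketitle

\section{Introduction.}

Voiculescu's microstates free entropy $\chi$ and free entropy dimension $\delta_0$ \cite{V2,V3} measure the size of the set of matrix approximations to a self-adjoint tuple. Upper estimates on $\delta_0$ come from $L^2$-cohomology \cite{BCG,CS,MiS}. For a lower estimate one has to produce matrices. Shlyakhtenko \cite{Sh}, following a suggestion of Guionnet, did this by finding stationary solutions of free stochastic differential equations with analytic coefficients. He deduced that $\delta_0>1$ for $q$-semicircular families \cite{BS} with small $q$. Dabrowski \cite{D1} extended the method to tuples with Lipschitz conjugate variables, and Miyagawa and Speicher \cite{MS} used his theorem to show that $\delta_0$ of a $q$-semicircular family is maximal for every $q$. We prove that the free entropy itself is finite.

\begin{thm}\label{thm:q}
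For every $n$ and every $-1<q<1$, the $q$-semicircular family $X=(X_1,\dots,X_n)$ satisfies
\[
\chi(X)\geq\frac n2\log\frac{2\pi en}{\Phi^*(X)}>-\infty .
\]
\end{thm}

Here $\Phi^*$ is the free Fisher information, and equality holds at $q=0$. As far as we know, finiteness of $\chi$ was previously available only for small $|q|$, through free transport \cite{GS}. Voiculescu \cite{V5} proved the same inequality for the non-microstates entropy $\chi^*$. That does not imply ours, since one can have $-\infty<\chi<\chi^*$ \cite{OA,Je}.

Theorem \ref{thm:q} is a case of a general result. Let $X=(X_1,\dots,X_n)$ be self-adjoint generators of a tracial von Neumann algebra $(M,\tau)$, let $A$ be the unital algebra they generate, and put $\cH=L^2(M\bar\otimes M^o)$. We call $M$ \emph{embeddable} if it embeds into $R^\omega$. A \emph{Markov map} is a unital, completely positive, trace-preserving map $\Psi$ between tracial von Neumann algebras. Its failure to be isometric on $L^2$ is measured by
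\[
\E_\Psi(x,y)=\re\big(\langle x,y\rangle-\langle\Psi x,\Psi y\rangle\big),\qquad \E_\Psi(x)=\E_\Psi(x,x).
\]
For tuples and matrices, inner products and these forms are summed over the entries.

Let $\partial=(\partial_1,\dots,\partial_m):A\to\cH^m$ be a derivation. It is \emph{real} if it intertwines the adjoint with the involution $a\otimes b\mapsto b^*\otimes a^*$. Put
\[
Q=(\partial_jX_i)_{i,j},\qquad \xi=(\partial^*\partial X_i)_i .
\]
We say that $\partial$ is \emph{tame} if it is real and closable, $\xi$ exists in $L^2(M)^n$, and
\begin{equation}\label{eq:tame}
\E_{\Psi\otimes\Psi}(Q)-\E_\Psi(\xi,X)\leq\omega\big(\E_\Psi(X)\big)\quad\text{for all Markov maps $\Psi$ on $M$.}
\end{equation}
The target of $\Psi$ is arbitrary, and $\omega$ is a fixed continuous nondecreasing function, positive on $(0,\infty)$, with $\int_0^1dr/\omega(r)=\infty$. This is a free version of the classical one-sided Osgood condition on the coefficients of an SDE. Neither $Q$ nor $\xi$ has to be bounded.

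\begin{thm}\label{thm:main}
Assume that $M$ is embeddable and that $\partial$ is tame.

(a) Let $V\subset\cH^n$ be the closed right $M\bar\otimes M^o$-module generated by the columns of $Q$. Then
\[
\delta_0(X)\geq\dim_{M\bar\otimes M^o}V .
\]

(b) If $\partial$ is the free difference quotient, then
\[
\chi(X)\geq\frac n2\log\frac{2\pi en}{\Phi^*(X)} .
\]
This inequality also holds if tameness is replaced by the Lipschitz condition of \cite{D1}, namely $\bar\partial_j\xi_i\in M\bar\otimes M^o$ for all $i,j$.
\end{thm}

Analytic coefficients satisfy \eqref{eq:tame} with linear $\omega$ (Lemma \ref{lem:analytic}), so (a) extends the main theorem of \cite{Sh}. Part (b) strengthens the conclusion $\delta_0=n$ of \cite{D1} under the same hypothesis.

The gain in (a) is clearest for groups. Let $G$ be generated by $g_1,\dots,g_n$, with word length $|\cdot|$. Let $Z\subset\ell^2(G)^n$ be the space of tuples $(c(g_i))_i$, where $c:G\to\ell^2(G)$ is a $1$-cocycle. Then
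\begin{equation}\label{eq:upper}
\delta_0(G)\leq\dim_{L(G)}Z=\beta_1^{(2)}(G)-\beta_0^{(2)}(G)+1
\end{equation}
by \cite{BCG,CS,MiS}. The lower estimate of \cite{Sh} uses only finitely supported cocycles, which are all inner when $G$ has one end. We can use the space $Z_0\subset Z$ of cocycles such that
\begin{equation}\label{eq:tail}
\sum_{|w|>L}|c(g_i)(w)|^2=O(L^{-2})\quad\text{as }L\to\infty,\qquad i=1,\dots,n.
\end{equation}

\begin{thm}\label{thm:group}
If $L(G)$ is embeddable, then $\delta_0(G)\geq\dim_{L(G)}\overline{Z_0}$. Moreover:

(a) Let $P$ be a projection in the closure of $M_n(\mathbb CG)$ under holomorphic functional calculus, with range in $Z$. Then $\delta_0(G)\geq(\Tr\otimes\tau)(P)$.

(b) Let $G$ be finitely presented, and let $D$ be the matrix of Fox derivatives of its relators, acting on $\ell^2(G)^n$. If $(\Tr\otimes\tau)(1_{(0,\lambda]}(|D|))=O(\lambda^2)$ as $\lambda\to0$, then
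\[
\delta_0(G)=\beta_1^{(2)}(G)-\beta_0^{(2)}(G)+1 .
\]
\end{thm}

Part (a) is the conjecture posed in \cite[Conjecture 1]{Sh}. The hypothesis of (b) holds if $D$ has closed range, and more generally if the Novikov--Shubin invariant $\alpha_2(G)$ exceeds $2$ (see \cite{L}). Earlier computations of $\delta_0$ for groups rest on splittings over amenable subgroups \cite{BDJ,Sh}. In Corollary \ref{cor:cox} we compute $\delta_0$ for Coxeter groups that have no splitting at all.

We now outline the proof. The equation behind it is the one in \cite{Sh}:
\begin{equation}\label{eq:SDE}
dX_t=Q(X_t)\#dS_t-\tfrac12\xi(X_t)\,dt .
\end{equation}
Stationary solutions exist in great generality in some larger algebra \cite{D2}. To act on microstates, however, a solution has to lie in the algebra generated by $X$ and the noise. We stay in that algebra and give up multiplicativity instead. For any real closable derivation with $\xi\in L^2$, we construct a Markov map that imitates \eqref{eq:SDE} for a time $h$ and loses only $o(h)$ of $\|X\|_2^2$. Condition \eqref{eq:tame} prevents these losses from being amplified under iteration, and a Markov map that loses little is almost a homomorphism. This plays the role of the Yamada--Watanabe argument \cite{YW}, and of the conservativity estimates used in \cite{D1}.

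Part (a) of Theorem \ref{thm:main} then follows by comparing microstate spaces at two scales, as in \cite{Sh}. For part (b) we run the process on matrices for a long time and show that it gains entropy until Stam's inequality stops it.

We do not prove equality in \eqref{eq:upper} for all embeddable groups, and we do not prove Theorem \ref{thm:main}(b) assuming only $\Phi^*(X)<\infty$. Remark \ref{rem:open} explains where the argument stops.

\section{Approximate stationary solutions.}

\subsection{Markov maps.}

Let $\Psi:M\to N$ be a Markov map. It is a contraction on $L^2$, and $\Psi^*\Psi$ is a symmetric Markov map on $M$. If $v$ is the cyclic vector of the bimodule associated with $\Psi^*\Psi$, then $2\E_\Psi(x)=\|xv-vx\|^2$. Hence
\begin{equation}\label{eq:leib}
\E_\Psi(xy)^{1/2}\leq\|x\|\,\E_\Psi(y)^{1/2}+\|y\|\,\E_\Psi(x)^{1/2}.
\end{equation}
Since $0\leq\Psi^*\Psi\leq1$ on $L^2(M)$, we also have
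\begin{equation}\label{eq:tensor}
\E_{\Psi\otimes\Psi}(U)\leq\E_{\Psi\otimes\id}(U)+\E_{\id\otimes\Psi}(U),\qquad U\in\cH .
\end{equation}
Stinespring's theorem gives $\|\Psi(xy)-\Psi(x)\Psi(y)\|_2\leq\|x\|\,\E_\Psi(y)^{1/2}$. By induction on the degree, for each polynomial $p$ there is a constant $C_p$, independent of $\Psi$, with
\begin{equation}\label{eq:mult}
\|\Psi(p(X))-p(\Psi X)\|_2\leq C_p\,\E_\Psi(X)^{1/2}.
\end{equation}
So if $\E_\Psi(X)$ is small, the law of $\Psi X$ is close to that of $X$.

\begin{lem}\label{lem:analytic}
Suppose that the entries of $Q$ and $\xi$ are power series in $X$ satisfying $\sum|\mathrm{coefficient}|\,\rho^{\mathrm{degree}}<\infty$ for some $\rho>\max_i\|X_i\|$. Then \eqref{eq:tame} holds with $\omega(r)=Cr$.
\end{lem}

\begin{proof}
Put $\rho_0=\max_i\|X_i\|$. By \eqref{eq:leib} and \eqref{eq:tensor}, the seminorm $\E^{1/2}$ of a monomial, or of a tensor product of two monomials, of total degree $d$ is at most $d\rho_0^{d-1}\E_\Psi(X)^{1/2}$. Sum over the monomials, and apply the Cauchy--Schwarz inequality to $\E_\Psi(\xi,X)$.
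\end{proof}

Let $S=(S_1,\dots,S_m)$ be a standard semicircular family free from $M$, and put $\cM=M*W^*(S)$. We write $(a\otimes b)\#s=asb$. The map $U\mapsto U\#S=\sum_jU_j\#S_j$ is an isometry from $\cH^m$ into $L^2(\cM)$. The free product $\Psi*\id:\cM\to N*W^*(S)$ is a Markov map which acts on reduced words letter by letter \cite{BD}. In particular,
\begin{equation}\label{eq:freeprod}
E_N\circ(\Psi*\id)=\Psi\circ E_M,\qquad(\Psi*\id)(U\#S)=((\Psi\otimes\Psi)U)\#S .
\end{equation}

\subsection{One step of the equation.}

The next lemma does not use \eqref{eq:tame}. The form in its proof is suggested by conditioning the Brownian motion in \eqref{eq:SDE} on its endpoint. The small added viscosity is a device from \cite{D1}, and the positivity argument is the usual one for Dirichlet forms \cite{Sa}.

\begin{lem}\label{lem:step}
Let $\partial$ be real and closable, and assume that $\xi$ exists. There are Markov maps $T_h:M\to\cM$ such that, as $h\to0$,
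\[
T_hX=X+\sqrt h\,Q\#S-\tfrac h2\xi+e_h,\qquad\|e_h\|_2=o(\sqrt h),\quad\|E_Me_h\|_2=o(h).
\]
\end{lem}

\begin{proof}
\emph{Step 1: two derivations.}
Let $\mathcal A\subset\cM$ be the algebra generated by $A$ and $S$, which is their algebraic free product. Extend $\partial$ to $\mathcal A$ by $\partial S_j=0$. Let $\nabla=(\nabla_1,\dots,\nabla_m)$ be the difference quotients in $S$, with $\nabla A=0$. Both are real derivations into the same bimodule $L^2(\cM\bar\otimes\cM^o)^m$.

The algebra $\mathcal A$ is spanned by the Wick words with letters $a_i\in A$. These are defined by $W(a_0)=a_0$, $W(a_0,j_1,a_1)=a_0S_{j_1}a_1$ and
\[
W(a_0,j_1,a_1,\dots,a_r)=a_0S_{j_1}W(a_1,j_2,\dots,a_r)-\delta_{j_1j_2}\tau(a_1)\,a_0W(a_2,j_3,\dots,a_r).
\]
They identify $L^2(\cM)$ with $\bigoplus_{r\geq0}L^2(M)^{\otimes(r+1)}\otimes(\mathbb C^m)^{\otimes r}$, and we call $r$ the degree. Write $\partial_ja=a'\otimes a''$ symbolically. Induction on $r$ gives
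\begin{align*}
\partial_jW(a_0,\dots,a_r)&=\sum_{i=0}^rW(a_0,\dots,a_i')\otimes W(a_i'',\dots,a_r),\\
\nabla_jW(a_0,\dots,a_r)&=\sum_{i:\,j_i=j}W(a_0,\dots,a_{i-1})\otimes W(a_i,\dots,a_r).
\end{align*}
In each sum, different terms lie in different bidegrees. It follows that $\partial$ and $\nabla$ are closable, that $\partial$ preserves the total degree, and that $\nabla$ lowers it by one. Let $\mathcal D\subset L^2(\cM)$ be the completion of $\mathcal A$ in their joint graph norm.

\emph{Step 2: a Markov resolvent.}
For $\kappa,\theta,\mu>0$ define a form on $\mathcal D$ by
\[
B(f,g)=\frac{(1+\kappa)\theta}2\langle\partial f,\partial g\rangle-\mu\sqrt\theta\,\langle\partial f,\nabla g\rangle+\frac{\mu^2}2\langle\nabla f,\nabla g\rangle .
\]
With $\delta=\sqrt\theta\,\partial-\mu\nabla$ we have $\re B(f,f)=\frac{\kappa\theta}2\|\partial f\|^2+\frac12\|\delta f\|^2$. By the Lax--Milgram theorem, each $f\in L^2(\cM)$ determines a unique $x=\mathcal G_\mu f\in\mathcal D$ with
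\begin{equation}\label{eq:res}
\langle x,g\rangle+B(x,g)=\langle f,g\rangle\qquad\text{for all }g\in\mathcal D.
\end{equation}
The map $\mathcal G_\mu$ commutes with the adjoint, because the derivations are real. It is unital and trace-preserving, because $B(1,\cdot)=B(\cdot,1)=0$.

To prove positivity, choose a nondecreasing $C^1$ function $\varphi$ with bounded derivative which is negative on $(-\infty,0)$ and zero on $[0,\infty)$. Let $a\in\mathcal A$ be self-adjoint. Approximating $\varphi$ by polynomials in $C^1$ on the spectrum of $a$ shows that $\varphi(a)\in\mathcal D$, with $\partial\varphi(a)=K\partial a$ and $\nabla\varphi(a)=K\nabla a$. Here $K$ is the divided difference of $\varphi$ evaluated at the left and right actions of $a$, so $0\leq K\leq\|\varphi'\|_\infty$. Therefore
\[
\re B(a,\varphi(a))=\tfrac{\kappa\theta}2\langle\partial a,K\partial a\rangle+\tfrac12\langle\delta a,K\delta a\rangle\geq0 .
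\]
Now let $f\geq0$ and $x=\mathcal G_\mu f$, and choose self-adjoint $a_i\in\mathcal A$ converging to $x$ in $\mathcal D$. The elements $\varphi(a_i)$ are bounded in $\mathcal D$ and converge to $\varphi(x)$ in $L^2$. Taking $g=\varphi(a_i)$ in \eqref{eq:res} and passing to the limit gives $\tau(x\varphi(x))\leq\tau(f\varphi(x))\leq0$. Thus $x\geq0$. The same argument applies to matrices over $\cM$, so $\mathcal G_\mu$ is a Markov map on $\cM$.

\emph{Step 3: degrees zero and one.}
Let $f_0$ and $F\#S$ be the components of $f$ of degrees $0$ and $1$, and let $x_0$ and $U\#S$ be those of $x=\mathcal G_\mu f$. Put $\theta'=(1+\kappa)\theta/2$, and let $\Delta=\partial^*\bar\partial$ on $L^2(M)$. Let $\Delta_1$ be the positive self-adjoint operator on $\cH^m$ associated with the closure of the form $U\mapsto\|\partial(U\#S)\|^2$. Testing \eqref{eq:res} against elements of degree $0$ and $1$ gives
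\begin{equation}\label{eq:triang}
x_0=(1+\theta'\Delta)^{-1}f_0,\qquad
U=\Big(1+\frac{\mu^2}2+\theta'\Delta_1\Big)^{-1}\big(F+\mu\sqrt\theta\,\bar\partial x_0\big).
\end{equation}

Put $u_0=0$, let $u_\nu$ be the positive solution of $u_\nu=u_{\nu-1}+1/(2u_\nu)$, and put $\mu_\nu=1/u_\nu$. Then
\[
u_\nu=\frac{u_{\nu-1}+\mu_\nu}{1+\mu_\nu^2/2},\qquad u_\nu^2-u_{\nu-1}^2=1-\frac1{4u_\nu^2}.
\]
The second identity shows that $u_\nu^2/\nu\to1$.

Fix an integer $\ell$, take $\kappa=1/\ell$ and $\theta=h/\ell$, and let $T$ be the restriction of $\mathcal G_{\mu_\ell}\cdots\mathcal G_{\mu_1}$ to $M$. As $h\to0$, the resolvents of $\theta'\Delta$ and $\theta'\Delta_1$ converge strongly. Since $\Delta X=\xi$, induction using \eqref{eq:triang} shows that
\[
E_MTX=X-(1+\ell^{-1})\tfrac h2\xi+o(h),
\]
and that the component of $TX$ of degree $1$ is $\sqrt h\,(u_\ell/\sqrt\ell)\,Q\#S+o(\sqrt h)$.

Define $T_h$ by letting $\ell\to\infty$ sufficiently slowly as $h\to0$. The components of $T_hX$ of degrees $0$ and $1$ are then as claimed. Since $\langle\xi,X\rangle=\|Q\|_2^2$, their squared norms add up to $\|X\|_2^2+o(h)$. As $T_h$ is a contraction, the remaining components have norm $o(\sqrt h)$.
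\end{proof}

\subsection{Iteration.}

Let $S^{(1)},S^{(2)},\dots$ be copies of $S$, free from each other and from $M$. Put $N_j=W^*(M,S^{(1)},\dots,S^{(j)})$.

\begin{prop}\label{prop:solution}
Let $\partial$ be tame and let $t>0$. For each $J$ put $h=t/J$. There are Markov maps $\Psi_j:M\to N_j$, $0\leq j\leq J$, depending on $J$, such that as $J\to\infty$
\begin{gather}
\max_{j\leq J}\E_{\Psi_j}(X)\to0,\label{eq:defect}\\
\max_{j\leq J}\Big\|\Psi_jX-X-\sum_{i<j}\Big(\sqrt h\,Q_i\#S^{(i+1)}-\frac h2\Psi_i\xi\Big)\Big\|_2\to0,\label{eq:euler}
\end{gather}
where $Q_i=(\Psi_i\otimes\Psi_i)Q$.
\end{prop}

\begin{proof}
Put $\Psi_0=\id$ and $\Psi_{j+1}=(\Psi_j*\id)\circ T_h$, identifying $S$ with $S^{(j+1)}$. By \eqref{eq:freeprod} and Lemma \ref{lem:step},
\[
\Psi_{j+1}X=\Psi_jX-\tfrac h2\Psi_j\xi+\sqrt h\,Q_j\#S^{(j+1)}+e^{(j)},
\]
where $\|e^{(j)}\|_2=o(\sqrt h)$ and $\|E_{N_j}e^{(j)}\|_2=o(h)$ uniformly in $j$. The tuples $e^{(j)}-E_{N_j}e^{(j)}$ are mutually orthogonal. So every partial sum of the $e^{(j)}$ has norm at most $\sqrt J\,o(\sqrt h)+J\,o(h)=o(1)$. This proves \eqref{eq:euler}.

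Splitting $\Psi_{j+1}X$ along $L^2(N_j)$ and its orthogonal complement gives
\[
\|\Psi_{j+1}X\|_2^2=\|\Psi_jX\|_2^2-h\langle\Psi_j\xi,\Psi_jX\rangle+h\|Q_j\|_2^2+o(h).
\]
Put $\epsilon_j=\E_{\Psi_j}(X)$, so that $\epsilon_0=0$. Using $\langle\xi,X\rangle=\|Q\|_2^2$ and then \eqref{eq:tame}, we obtain
\[
\epsilon_{j+1}-\epsilon_j=h\big(\E_{\Psi_j\otimes\Psi_j}(Q)-\E_{\Psi_j}(\xi,X)\big)+o(h)\leq h\big(\omega(\epsilon_j)+\gamma_J\big),
\]
where $0<\gamma_J\to0$. Let $\bar\epsilon_j=\max_{i\leq j}\epsilon_i$. Since $\omega$ is nondecreasing, $\bar\epsilon_j$ satisfies the same inequality, and summing over $j$ gives
\[
\int_0^{\bar\epsilon_J}\frac{dr}{\omega(r)+\gamma_J}\leq t .
\]
The divergence of $\int_0dr/\omega(r)$ now forces $\bar\epsilon_J\to0$.
\end{proof}

\begin{rem}\label{rem:dab}
Let $\partial$ be the free difference quotient, and assume the Lipschitz condition of Theorem \ref{thm:main}(b) in place of tameness. Dabrowski \cite{D1} constructs a stationary solution of \eqref{eq:SDE} adapted to a free Brownian motion $(S_u)$. That is, there are trace-preserving embeddings $\alpha_u:M\to M*W^*(S_v:v\leq u)$ with
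\[
\alpha_u(X)=X+S_u-\tfrac12\int_0^u\alpha_v(\xi)\,dv .
\]
Let $S^{(j)}$ be the normalized increments over steps of length $h$, and put $\Psi_j=E_{N_j}\circ\alpha_{jh}$. The paths $\alpha_u(X)$ and $\alpha_u(\xi)$ are continuous in $L^2$, and along $J=2^i$ the algebras $N_J$ increase to $W^*(M,S_v:v\leq t)$. So \eqref{eq:defect} and \eqref{eq:euler} hold along this sequence.
\end{rem}

\section{An Otto--Villani type estimate and its matrix form.}

Estimates of the following kind go back to \cite{OV,BV}. The one in \cite{Sh} has error $O(t)$. An error $o(\sqrt t)$ will be enough for us.

\begin{prop}\label{prop:OV}
Let $\partial$ be tame and let $\eta>0$. There is $t_0>0$ such that for each $t<t_0$ and all sufficiently large $J$,
\[
\|\Psi_JX-X-\sqrt t\,Q\#\bar S\|_2\leq\eta\sqrt t,\qquad\text{where }\bar S=J^{-1/2}\sum_{j=1}^JS^{(j)} .
\]
\end{prop}

\begin{proof}
By \eqref{eq:euler}, $\|\Psi_jX-X\|_2\leq\sqrt t\,\|Q\|_2+t\|\xi\|_2+o(1)$ as $J\to\infty$. By \eqref{eq:mult} and \eqref{eq:defect}, for each $a\in A$ the quantity $\max_j\|\Psi_ja-a\|_2$ is therefore small when $t$ is small and $J$ is large. The maps $\Psi_j\otimes\Psi_j$ are contractions and $A\otimes A$ is dense in $\cH$. Hence $\max_j\|Q_j-Q\|_2\leq\eta/2$ for such $t$ and $J$. By \eqref{eq:euler} and orthogonality of the increments, the norm in the statement is at most $\frac\eta2\sqrt t+\frac t2\|\xi\|_2+o(1)$.
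\end{proof}

Fix $R>\max_i\|X_i\|$. Write $\Gamma(l,k,\varepsilon)=\Gamma_R(X;l,k,\varepsilon)$ for the set of $n$-tuples of self-adjoint $k\times k$ matrices of norm at most $R$ whose moments of degree at most $l$ are within $\varepsilon$ of those of $X$. If $M$ is embeddable, this set is nonempty for all large $k$. Distances and volumes refer to the norm $\|\cdot\|_2$ of the normalized trace. The orthonormal coordinates of a GUE matrix are then independent Gaussians of variance $k^{-2}$.

Let $\mathbf S$ be a finite semicircular family free from $M$, and let $s$ be a corresponding family of independent GUE matrices. We say that a statement about $(x,s)$ holds \emph{typically} if for every $\gamma>0$ there are $l',\varepsilon',k_0$ such that it has probability at least $1-\gamma$ for all $k\geq k_0$ and all $x\in\Gamma(l',k,\varepsilon')$.

Typically, the matrices in $s$ have norm at most $3$, and any given moment of $(x,s)$ is within any given distance of that of $(X,\mathbf S)$. Indeed, otherwise a sequence of counterexamples $x$ would contradict the asymptotic freeness of GUE matrices from bounded deterministic matrices \cite{AGZ}.

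\begin{lem}\label{lem:matrix}
Let $Y$ be a self-adjoint $n$-tuple in $W^*(X,\mathbf S)$ with $\|Y_i\|\leq\|X_i\|$, whose moments of degree at most $l$ are within $\varepsilon/2$ of those of $X$. Let $p$ be an $n$-tuple of self-adjoint polynomials with $\|Y-p(X,\mathbf S)\|_2<\gamma$. Then there is a continuous function $y=y(x,s)$ such that typically $y\in\Gamma(l,k,\varepsilon)$ and $\|y-p(x,s)\|_2<\gamma$.
\end{lem}

\begin{proof}
By Kaplansky's theorem we may assume that $Y=\tilde p(X,\mathbf S)$ for self-adjoint polynomials $\tilde p$, at the cost of replacing $\varepsilon/2$ by $2\varepsilon/3$. Put $y_i=f(\tilde p_i(x,s))$, where $f$ is the nearest-point map from $\mathbb R$ onto $[-R,R]$. Since $f(Y_i)=Y_i$, the claim follows by approximating $f$ by polynomials on a bounded interval.
\end{proof}

By \eqref{eq:mult} and \eqref{eq:defect}, the tuple $Y=\Psi_JX$ satisfies the conditions on $Y$ in this lemma once $J$ is large.

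\section{An estimate on free entropy, and $q$-semicircular families.}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Here $Q$ is the identity matrix and $\xi$ is the tuple of conjugate variables. Put $\beta=\|\xi\|_2/2$, so that $4\beta^2=\Phi^*(X)$. Let $d=nk^2$ be the real dimension of the matrix space. With our normalization of volume,
\[
\chi(X)\geq\inf_{l,\varepsilon}\limsup_{k\to\infty}\big(k^{-2}\log\operatorname{Vol}\Gamma_{R+1}(X;l,k,\varepsilon)+n\log k\big).
\]
Fix $l,\varepsilon$ and $\eta>0$. Choose $\sigma>0$ so small that $y\in\Gamma(l,k,\varepsilon)$ and $\max_i\|g_i\|\leq3\sqrt\sigma$ imply $y+g\in\Gamma'_k:=\Gamma_{R+1}(X;l,k,2\varepsilon)$. From now on $g$ is $\sqrt\sigma$ times a GUE $n$-tuple, independent of everything else.

\emph{Step 1: a bounded drift cannot keep the entropy low.}
Let $B_u$ be a Brownian motion on the matrix space such that $B_1$ is a GUE tuple. Let $x$ be deterministic and put
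\[
z_u=x+B_u+\int_0^ub_v\,dv,
\]
where $b$ is any adapted step process with $\|b_v\|_2\leq\beta$. Let $\rho_u$ be the density of $z_u+g$, with differential entropy $H(u)$ and Fisher information $I(u)=\int|\nabla\rho_u|^2/\rho_u$. By It\^o's formula,
\[
\partial_u\rho_u=\frac1{2k^2}\Delta\rho_u-\operatorname{div}(\bar b_u\rho_u),\qquad\bar b_u=\mathbb E[b_u\mid z_u+g],\quad\|\bar b_u\|_2\leq\beta .
\]
The density is a Gaussian convolution of a law with Gaussian tails, so we may differentiate and integrate by parts. This gives
\[
H'\geq\frac I{2k^2}-\beta\sqrt I .
\]
Put $H_*=\frac d2\log\frac{2\pi en}{k^2\Phi^*(X)}$. Stam's inequality \cite{St} states that $I\geq2\pi ed\,e^{-2H/d}$. So whenever $H\leq H_*-\eta d$, we have $\sqrt I\geq2k^2\beta e^\eta$ and hence $H'\geq2k^2\beta^2\eta$. On the other hand, $H_*-H(0)=\frac d2\log\frac n{\sigma\Phi^*(X)}$. Consequently there is a time $t$, independent of $k$, $x$ and $b$, such that
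\begin{equation}\label{eq:gain}
\Ent(z_t+g)=H(t)\geq H_*-\eta d .
\end{equation}

\emph{Step 2: a drift that keeps $z_t$ near the microstates.}
Let $\gamma>0$. Apply Proposition \ref{prop:solution}, or Remark \ref{rem:dab}, with this $t$. Note that $\|\frac12\Psi_j\xi\|_2\leq\beta$. For large $J$ we can therefore approximate $-\frac12\Psi_j\xi$ by tuples $p_j$ of self-adjoint polynomials in $X,S^{(1)},\dots,S^{(j)}$ so that $\|p_j\|_2<\beta$ and
\[
\Big\|\Psi_JX-X-\sum_{j<J}\big(\sqrt h\,S^{(j+1)}+hp_j\big)\Big\|_2<\gamma .
\]
Put $s^{(j)}=h^{-1/2}(B_{jh}-B_{(j-1)h})$. For $jh\leq u<(j+1)h$, let $b_u=p_j(x,s^{(1)},\dots,s^{(j)})$ if this tuple has norm at most $\beta$, and let $b_u=0$ otherwise. Typically the second case never occurs.

By Lemma \ref{lem:matrix}, for all large $k$ we can choose $x\in\Gamma(l,k,\varepsilon)$ and a random tuple $y$ such that, with probability at least $1-\gamma$, $y\in\Gamma(l,k,\varepsilon)$ and $\|y-z_t\|_2<\gamma$. On the exceptional event redefine $y=x$. We have $\mathbb E\|z_t-x\|_2^4\leq C$, with $C$ depending only on $n,t,\beta$. Thus $\mathbb E\|y-z_t\|_2^2\leq\gamma^2+\sqrt{C\gamma}$.

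For $0\leq v\leq1$, the Fisher information of $z_t+v(y-z_t)+g$ is at most that of $g$, which is $dk^2/\sigma$. Differentiating the entropy in $v$, as in Step 1, gives
\[
|\Ent(y+g)-\Ent(z_t+g)|\leq k^2\sqrt{n/\sigma}\,\big(\mathbb E\|y-z_t\|_2^2\big)^{1/2}.
\]
Choose $\gamma$ so that the right side is at most $\eta d$. Then \eqref{eq:gain} yields
\begin{equation}\label{eq:ent}
k^{-2}\Ent(y+g)+n\log k\geq\frac n2\log\frac{2\pi en}{\Phi^*(X)}-2n\eta .
\end{equation}

\emph{Step 3: from entropy to volume.}
The probability $\pi_k$ that $y+g\in\Gamma'_k$ tends to $1$, and $\mathbb E\|y+g\|_2^2$ is bounded by a constant $C'$. Condition on this event and on its complement. The entropy is at most $\log\operatorname{Vol}\Gamma'_k$ on the first, and at most that of a Gaussian with second moment $C'/(1-\pi_k)$ on the second. So the left side of \eqref{eq:ent} is at most
\[
\pi_k\big(k^{-2}\log\operatorname{Vol}\Gamma'_k+n\log k\big)+(1-\pi_k)\frac n2\log\frac{2\pi eC'}{n(1-\pi_k)}+\frac{\log2}{k^2}.
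\]
The last two terms tend to $0$. Since $l$, $\varepsilon$ and $\eta$ were arbitrary, the inequality follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:q}]
The $q$-semicircular family is embeddable \cite{Sn}. By \cite[Theorem 1.1]{MS} it has conjugate variables, and they satisfy Dabrowski's Lipschitz condition. So $\Phi^*(X)<\infty$ and Theorem \ref{thm:main}(b) applies. Alternatively, one can avoid Remark \ref{rem:dab} by applying Lemma \ref{lem:analytic} to the power series for the conjugate variables in \cite[\S6]{MS}.
\end{proof}

\section{An estimate on free entropy dimension.}

\subsection{The general case.}

Let $P_r(E)$ be the largest size of an $r$-separated subset of $E$, and put
\[
\mathbb P_r=\inf_{l,\varepsilon}\limsup_{k\to\infty}k^{-2}\log P_r(\Gamma(l,k,\varepsilon)).
\]
Jung's packing formula \cite{J1} gives $\delta_0(X)\geq\limsup_{r\to0}\mathbb P_r/|\log r|$. Embeddability gives $\mathbb P_r\geq0$.

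\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
For an $n\times m$ matrix $U$ over $\cH$, let $\nu_U(\sigma)$ be the trace of $1_{(\sigma,\infty)}(|U|)$ with respect to $\Tr\otimes\tau\otimes\tau$. Then $\nu_Q(0)=\dim V$. We may assume that this is positive. Fix $0<d<\dim V$, and choose $\sigma>0$ with $\nu_Q(2\sigma)>d$. Put
\[
c=\frac4\sigma\sqrt{\frac ed},\qquad\rho=\|Q\|_2+3,
\]
and let $0<\eta<\min(1/3,1/c)$.

Choose a matrix $Q'$ of polynomial tensors, fixed by the involution $a\otimes b\mapsto b^*\otimes a^*$, with $\|Q-Q'\|_2<\eta$ and $\nu_{Q'}(\sigma)>d$. This is possible because $\nu_{Q'}(\sigma)\geq\nu_Q(2\sigma)-\sigma^{-2}\|Q-Q'\|_2^2$. For a microstate $x$, let $q_x:(M_k^{sa})^m\to(M_k^{sa})^n$ be the linear map $s\mapsto Q'(x)\#s$. These maps are uniformly bounded. The moments of $q_x^*q_x$ with respect to $k^{-2}\Tr$ approach those of $Q'^*Q'$ as the microstates improve. So $q_x$ has at least $dk^2$ singular values greater than $\sigma$ for all sufficiently good microstates $x$.

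Let $t_0$ be given by Proposition \ref{prop:OV}, let $t<t_0$, and fix $l,\varepsilon$. Apply Lemma \ref{lem:matrix} to $Y=\Psi_JX$, with $J$ large, and to $p=X+\sqrt t\,Q'\#\bar S$. The matrix counterpart $\bar s$ of $\bar S$ is again a GUE tuple. We obtain $l',\varepsilon'$ such that, for large $k$ and every $x\in\Gamma(l',k,\varepsilon')$, with probability at least $1/2$ the point $x+\sqrt t\,q_x\bar s$ is within $3\eta\sqrt t$ of the set
\[
E_x=\{y\in\Gamma(l,k,\varepsilon):\|y-x\|_2\leq\rho\sqrt t\}.
\]
Here we also used that typically $\|q_x\bar s\|_2\leq\|Q\|_2+2$.

Let $F_x$ be a maximal $\eta\sqrt t$-separated subset of $E_x$. The balls of radius $4\eta\sqrt t$ centered in $F_x$ then carry at least half of the law of $x+\sqrt t\,q_x\bar s$. This Gaussian has standard deviation at least $\sigma\sqrt t/k$ in $d'=\lceil dk^2\rceil$ principal directions. The unit ball of $\mathbb R^{d'}$ has volume at most $(2\pi e/d')^{d'/2}$. Projecting onto these directions shows that each ball has probability at most
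\[
\Big(\frac{2\pi e\cdot16\eta^2t}{d'}\Big)^{d'/2}\Big(\frac{2\pi\sigma^2t}{k^2}\Big)^{-d'/2}\leq(c\eta)^{dk^2}.
\]
Therefore $|F_x|\geq\frac12(c\eta)^{-dk^2}$.

If $x$ runs over a $3\rho\sqrt t$-separated subset of $\Gamma(l',k,\varepsilon')$, the sets $F_x$ are disjoint and their union is $\eta\sqrt t$-separated. Since $l,\varepsilon$ were arbitrary,
\[
\mathbb P_{\eta\sqrt t}\geq\mathbb P_{3\rho\sqrt t}+d\log\frac1{c\eta}\qquad\text{for all }t<t_0 .
\]
Iterating along a geometric sequence of radii with ratio $\eta/(3\rho)$ gives
\[
\delta_0(X)\geq d\,\frac{\log(1/(c\eta))}{\log(3\rho/\eta)} .
\]
The constants $c$ and $\rho$ do not depend on $\eta$. Let $\eta\to0$, and then let $d\to\dim V$.
\end{proof}

\subsection{Groups.}

Let $M=L(G)$, with canonical unitaries $u_g$. Let $X$ consist of the real and imaginary parts of $u_{g_1},\dots,u_{g_n}$, so that $\delta_0(G)=\delta_0(X)$. Cocycles satisfy $c(gg')=c(g)+u_gc(g')$, and $Z$ is a right $L(G)$-module.

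\begin{proof}[Proof of Theorem \ref{thm:group}]
Let $c_1,\dots,c_m$ be real-valued cocycles satisfying \eqref{eq:tail}, and define
\[
\partial_ju_g=\sqrt{-1}\,\sum_{w\in G}c_j(g)(w)\,u_w\otimes u_{w^{-1}g}.
\]
The cocycle identity shows that $\partial$ is a real derivation on $\mathbb CG$. The vector $\partial_ju_g$ is orthogonal to $u_w\otimes u_{w'}$ unless $ww'=g$. Hence $\partial^*$ is densely defined, and
\[
\partial^*\partial u_g=\Big(\sum_j\|c_j(g)\|_2^2\Big)u_g .
\]
Thus each entry of $\xi$ is a nonnegative multiple of the corresponding entry of $X$, and $\E_\Psi(\xi,X)\geq0$.

Put $r=\E_\Psi(X)=\sum_i\E_\Psi(u_{g_i})$. By \eqref{eq:leib}, $\E_\Psi(u_w)\leq\min(1,r|w|^2)$. In the sum defining $\partial_ju_g$, the first legs are orthonormal and so are the second legs. So \eqref{eq:tensor} gives
\begin{align*}
\E_{\Psi\otimes\Psi}(Q)&\leq\sum_{i,j}\sum_w|c_j(g_i)(w)|^2\big(\E_\Psi(u_w)+\E_\Psi(u_{w^{-1}g_i})\big)\\
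&\leq2\sum_{i,j}\sum_w|c_j(g_i)(w)|^2\min\big(1,r(|w|+1)^2\big).
\end{align*}
By \eqref{eq:tail}, each dyadic shell with $|w|\leq r^{-1/2}$ contributes $O(r)$, and so do all the remaining $w$ together. Hence \eqref{eq:tame} holds with $\omega(r)=Cr\log(e+1/r)$, and $\partial$ is tame.

Since $\partial_j(u_g^*)=-u_g^*\partial_j(u_g)u_g^*$, the module $V$ is isomorphic to the one generated by the columns $(\partial_j(u_{g_i})u_{g_i}^*)_i$. Up to a scalar, these are the images of the columns $(c_j(g_i))_i$ under the trace-preserving embedding $L(G)\to M\bar\otimes M^o$ given by $u_w\mapsto u_w\otimes u_w^*$. So $\dim V$ equals the dimension of the closed $L(G)$-module generated by $c_1,\dots,c_m$.

The space $Z_0$ is invariant under right translations and complex conjugation. Hence $\overline{Z_0}$ is the closure of an increasing union of such modules, and Theorem \ref{thm:main}(a) gives $\delta_0(G)\geq\dim\overline{Z_0}$.

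(a) We use the Lipschitz algebra of the word length \cite{C}. Let $\Lambda$ be the operator of multiplication by $|w|$ on $\ell^2(G)^n$. Consider the operators $T\in M_n(L(G))$ for which $t\mapsto e^{it\Lambda}Te^{-it\Lambda}$ is Lipschitz in norm. They form an algebra containing $M_n(\mathbb CG)$. The resolvent identity and Cauchy's formula show that it is closed under holomorphic functional calculus. So it contains $P$.

Let $v$ be the basis vector supported at the identity in one of the $n$ coordinates. Then $\Lambda v=0$, so $t\mapsto e^{it\Lambda}Pv$ is Lipschitz and $Pv$ lies in the domain of $\Lambda$. This implies \eqref{eq:tail}. Thus the columns of $P$ belong to $Z_0$. They generate the range of $P$, whose dimension is $(\Tr\otimes\tau)(P)$.

(b) We have $Z=\ker D$, and we may assume that $D\neq0$. Let $P$ be the projection onto $Z$, and put $F(\lambda)=(\Tr\otimes\tau)(1_{(0,\lambda]}(|D|))$. For an integer $L\geq1$, define a polynomial $f_L$ of degree $L-1$ by
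\[
f_L(\|D\|^2\sin^2\theta)=\Big(\frac{\sin L\theta}{L\sin\theta}\Big)^2 .
\]
Then $f_L(0)=1$, and $0\leq f_L(\lambda^2)\leq\min(1,\|D\|^2/(L\lambda)^2)$ for $0<\lambda\leq\|D\|$. Since $F(\lambda)=O(\lambda^2)$, a dyadic decomposition gives
\[
\|P-f_L(D^*D)\|_2^2\leq\int_0^\infty\min\Big(1,\frac{\|D\|^4}{(L\lambda)^4}\Big)\,dF(\lambda)=O(L^{-2}).
\]
The entries of $f_L(D^*D)$ are supported in a ball of radius $O(L)$. So the columns of $P$ satisfy \eqref{eq:tail}, and $\overline{Z_0}=Z$. Now use \eqref{eq:upper}.
\end{proof}

\begin{cor}\label{cor:cox}
Let $n\geq3$, and let $G=\langle g_1,\dots,g_n\mid g_i^2,\ (g_ig_j)^{m_{ij}}\rangle$ be a Coxeter group with $n<m_{ij}<\infty$ for all $i\neq j$. Then
\[
\delta_0(G)=\frac n2-\sum_{i<j}\frac1{2m_{ij}}>1 .
\]
In particular, $L(G)$ is not strongly $1$-bounded in the sense of \cite{J2}.
\end{cor}

These groups have Serre's property FA, since all $g_i$ and $g_ig_j$ have finite order. They therefore have one end, and the estimate of \cite{Sh} gives only $\delta_0(G)\geq1$.

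\begin{proof}
The group $G$ is finitely generated and linear. So it is residually finite, and $L(G)$ is embeddable.

Consider the Davis complex \cite{Dav}. Its edges are the pairs $\{w,g_iw\}$, and its faces are the $2m_{ij}$-gons $G_{ij}w$, where $G_{ij}=\langle g_i,g_j\rangle$. The relations $g_i^2=1$ say that $(c(g_i))_i$ is an antisymmetric function on oriented edges. The other relations say that this function is closed. So $Z$ is the kernel of the coboundary map $d$ from $\ell^2$ $1$-cochains to $\ell^2$ $2$-cochains. These two modules have dimensions $n/2$ and $\sum_{i<j}1/(2m_{ij})$.

We will show that $d^*$ is bounded below. Then $d$ is onto, so $\dim Z$ is the number in the statement. Moreover, the projection onto $Z$ is then the spectral projection of an element of $M_n(\mathbb CG)$ at an isolated point of its spectrum. Theorem \ref{thm:group}(a) and \eqref{eq:upper} complete the proof.

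Call $i$ a \emph{descent} of $w$ if $|g_iw|<|w|$. The \emph{height} of a vertex in a face is its length minus the length of the shortest vertex of that face. Recall that $i$ and $j$ are both descents of $w$ exactly when $w$ is the top vertex of $G_{ij}w$. We need the following fact about Coxeter groups with all $m_{ij}\geq4$, which is presumably well known: \emph{if $w$ has height at least $2$ in $G_{ij}w$, then it has no descent $k\notin\{i,j\}$.}

Suppose that $w$ is a shortest counterexample. We may assume that $j$ is a descent of $w$ and that $i$ is a descent of $g_jw$. Since $w$ is the top of $G_{jk}w$, the index $k$ is a descent of $g_jw$. So $g_jw$ is the top of $G_{ik}g_jw$, and $i$ is a descent of $w'=g_kg_jw$. But $w'$ has height $m_{jk}-2\geq2$ in $G_{jk}w$. Thus $w'$ is a shorter counterexample, a contradiction.

Call an edge \emph{high} in a face if its shorter endpoint has height at least $2$ there, and \emph{low} if that endpoint has height $0$. Put $m=\min m_{ij}$. Each face has exactly two low edges and at least $2m-4$ high ones. By the fact just proved, an edge that is high in one face is low in the other $n-2$ faces that contain it.

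Let $z$ be a square-summable function on the faces, and restrict $d^*z$ to the edges that are high in some face. The restriction is $d_1z+d_2z$, where $d_1$ records the high incidences and $d_2$ the low ones. Each of these edges is high in exactly one face, so $\|d_1z\|^2\geq(2m-4)\|z\|^2$. The matrix $d_2$ has entries $0,\pm1$, with at most two nonzero entries per face and $n-2$ per edge, so $\|d_2\|^2\leq2(n-2)$. Hence
\[
\|d^*z\|\geq\big(\sqrt{2m-4}-\sqrt{2n-4}\big)\|z\|,
\]
and the constant is positive because $m>n$. Finally, $m\geq n+1$ gives $\dim Z\geq\frac{n(n+3)}{4(n+1)}>1$.
\end{proof}

\begin{rem}\label{rem:open}
It is natural to ask whether Theorem \ref{thm:main} holds without \eqref{eq:tame}. This would give equality in \eqref{eq:upper} for all embeddable groups, and finite $\chi$ for all embeddable tuples with $\Phi^*<\infty$. We have neither a proof nor a counterexample. Condition \eqref{eq:tame} enters our argument only in the proof of \eqref{eq:defect}. Without it, the loss $o(h)$ in a single step may grow to a positive loss in finite time. For derivations coming from group cocycles, Dabrowski \cite{D1,D2} observed that an adapted stationary solution exists only if an associated Markov chain does not explode. Treating slowly decaying cocycles thus seems to require a source of microstates other than \eqref{eq:SDE}.
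\end{rem}

\end{document}
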